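\documentclass[12pt,oneside,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.0cm,right=3.0cm,top=2.0cm,bottom=2.0cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Conformally Flat Metrics of Positive Scalar Curvature in Dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}
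\maketitle

\begin{abstract}
We prove that the space of locally conformally flat metrics of positive scalar curvature on a closed, connected, orientable $3$-manifold is either empty or contractible. This settles a question of R.~Bamler and B.~Kleiner. The main tool is a flow on convex cocompact Kleinian groups which lengthens every closed geodesic when the limit set has Hausdorff dimension less than one. We also show that a locally conformally flat scalar-flat metric on a closed $4$-manifold is flat, is modelled on $\HH^2\times S^2$, or deforms to locally conformally flat metrics of positive scalar curvature.
\end{abstract}

\noindent{\small\textbf{\textit{Keywords---}} Scalar curvature, locally conformally flat manifolds, spaces of metrics, Kleinian groups, Hausdorff dimension, strip deformations, sphere systems.}

\tableofcontents

\section{Introduction}

Locally conformally flat (LCF) metrics are scarce: on a closed manifold of dimension at least three, their conformal classes depend, up to diffeomorphism, on finitely many parameters. In dimension~$3$ they nevertheless serve as normal forms for metrics of positive scalar curvature (PSC). Marques \cite{Mar12} deforms every PSC metric on a closed orientable $3$-manifold to an LCF one. Bamler and Kleiner \cite{BK19} do this for families, and prove that the space of PSC metrics is empty or contractible. Both deformations come from the Ricci flow, which does not preserve local conformal flatness, so they do not determine the topology of the space of normal forms.

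Bamler and Kleiner ask whether this smaller space is also empty or contractible \cite[Question~1.8]{BK19}. Deng \cite[Theorem~D]{Den26} shows that it is when the fundamental group is finite and when the manifold is $S^2\times S^1$. In these cases each of the conformal classes contains a round or a cylindrical metric. There is no such representative when the fundamental group is not virtually cyclic, and to our knowledge the question has remained open for every such manifold that carries a PSC metric. We answer it in general. All spaces of metrics have the $C^\infty$ topology.

\begin{maintheorem}\label{A}
Let $M^3$ be a closed, connected, orientable $3$-manifold. Then the space of locally conformally flat metrics of positive scalar curvature on $M^3$ is either empty or contractible. The same holds for the space of their conformal classes.
\end{maintheorem}

Combined with \cite[Theorems~1.1 and~1.6]{BK19}, this shows that the inclusion of the LCF metrics with PSC into all PSC metrics is a homotopy equivalence.

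Our starting point is the method by which Deng \cite{Den25} solves Noronha's problem on scalar-flat $4$-manifolds. The theorems of Schoen and Yau turn the curvature hypothesis into an upper bound for the Hausdorff dimension of a limit set, and this bound is then played against the topological dimension. In our case the Hausdorff dimension is less than $1/2$, so the topological dimension is zero. We use the reason for this implication, which goes back to Szpilrajn \cite{Szp37}: almost every round sphere misses the limit set. Such a sphere is usually only immersed in $M$, so one cannot cut along it and insert a cylinder. One can, however, insert a cylinder infinitesimally, and average over all the spheres. The result is a flow on Kleinian groups, defined in every dimension. Write $\ell_\rho$ for the translation length and $\delta(\rho)$ for the critical exponent of a representation $\rho$.

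\begin{maintheorem}\label{B}
Let $\Gamma$ be an infinite, finitely generated group, and let $\X$ be the space of convex cocompact representations $\Gamma\to\Conf(S^n)$, $n\ge2$.
\begin{enumerate}
\item[(1)] For every compact set $\mathcal K\subset\{\delta<1\}\subset\X$ there are $\kappa>0$ and a continuous map $\mathcal K\times[0,\infty)\to\X$, $(\rho,t)\mapsto\rho_t$, such that $\rho_0=\rho$ and
\[
\ell_{\rho_t}\ge e^{\kappa t}\ell_\rho,\qquad \delta(\rho_t)\le e^{-\kappa t}\delta(\rho).
\]
In particular, $\{\delta<a\}\hookrightarrow\{\delta<1\}$ is a homotopy equivalence for $0<a\le1$.
\item[(2)] If $\rho\in\X$ and $\delta(\rho)=1$, then either the limit set of $\rho$ is a round circle, or there is a $C^1$ path $\rho_t$ in $\X$ with $\rho_0=\rho$ and $\delta(\rho_t)<1$ for $t>0$.
\end{enumerate}
\end{maintheorem}

The flow is an averaged version of Thurston's strip deformations of hyperbolic surfaces \cite{Thu86}, whose infinitesimal theory is developed by Danciger, Gu\'eritaud and Kassel \cite{DGK16}. Its cocycle is built like the bending cocycles of Johnson and Millson \cite{JM87}, with a Crofton integral in place of a sum. To make $\kappa$ independent of time, we use carrier graphs of nearly minimal length, in the spirit of \cite{Whi02,KW03,Sou08}. Hou \cite{Hou26} uses such graphs to show that groups of given rank and very small Hausdorff dimension are classical Schottky groups. Theorem~\ref{B} shows that every compact family with $\delta<1$ can be moved into that range.

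Theorem~\ref{A} follows in three steps. First, the flow deforms a compact family of conformal classes until each of them is cut by long round necks into pieces with finite fundamental group. Second, the classes with a prescribed system of necks form a weakly contractible space. Here we rely on Bamler and Kleiner's theorem on round metrics, that is, on the generalized Smale conjecture. Third, different systems of necks are related by surgery on spheres, as in Hatcher \cite{Hat95} and Boyd, Bregman and Steinebrunner \cite{BBS24}.

In dimension~$4$ the value $\delta=1$ corresponds to zero scalar curvature. Deng \cite[Theorem~C]{Den25} determines the closed LCF scalar-flat $4$-manifolds with $\pi_2\ne0$. The second part of Theorem~\ref{B} deals with the others.

\begin{maintheorem}\label{C}
Let $(M^4,g)$ be a closed, connected, LCF, scalar-flat $4$-manifold. Then one of the following holds:
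\begin{enumerate}
\item[(i)] $g$ is flat;
\item[(ii)] the Riemannian universal cover is homothetic to $\HH^2\times S^2$;
\item[(iii)] there is a continuous path $g_t$ of LCF metrics with $g_0=g$ and $\Sc_{g_t}>0$ for $t>0$.
\end{enumerate}
\end{maintheorem}

In case (iii), the manifold therefore appears in the list of Chen, Tang and Zhu \cite{CTZ12}; see Izeki \cite{Ize95} for an earlier form of that list, up to finite covers.

\paragraph*{Organization of the Paper.}
Section~\ref{2} collects the facts on Kleinian groups that we use. In Section~\ref{3}, we construct the flow and prove Theorem~\ref{B}. In Section~\ref{4}, we study conformal structures with necks and prove Theorem~\ref{A}. Section~\ref{5} contains the proof of Theorem~\ref{C}.

\section{Kleinian groups and scalar curvature}\label{2}

Let $\HH=\HH^{n+1}$, $n\ge2$, be the hyperbolic ball with origin $o$, and let $G=\Conf(S^n)=\mathrm{Isom}(\HH)$. We regard its Lie algebra $\mathfrak g$ as the space of Killing fields on $\HH$. A representation $\rho:\Gamma\to G$ of a finitely generated group is \emph{convex cocompact} if it is injective and $\gamma\mapsto\rho(\gamma)o$ is a quasi-isometric embedding. We denote by $\X\subset\Hom(\Gamma,G)$ the set of these representations. We write $\Lambda_\rho$ for the limit set, $\CH_\rho\subset\HH$ for its convex hull, and $\Omega_\rho=S^n\setminus\Lambda_\rho$. The critical exponent is
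\[
\delta(\rho)=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}e^{-s\,d(o,\rho(\gamma)o)}<\infty\Big\}.
\]
For $\rho\in\X$ every limit point is conical. Sullivan \cite{Sul79} shows that $\delta(\rho)=\dim_{\mathcal H}\Lambda_\rho$, and that $\Lambda_\rho$ has finite Hausdorff measure in this dimension. The set $\Lambda_\rho$ is equivariantly homeomorphic to the Gromov boundary $\partial\Gamma$. It is totally disconnected if and only if $\Gamma$ is virtually free (see \cite{KB02}), and this is the case whenever $\delta(\rho)<1$.

For an infinite virtually free group $\Gamma$ we use the following standard facts.
\begin{enumerate}
\item[(K1)] Since $H^2(\Gamma,\mathfrak g)=0$ for every representation, $\Hom(\Gamma,G)$ is a smooth manifold \cite{NR67}. Its tangent vectors at $\rho$ are the cocycles $V:\Gamma\to\mathfrak g$, through $V(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}$.
\item[(K2)] The set $\X$ is open, and the quasi-isometry constants of the orbit maps are locally uniform on it. The homeomorphism $\partial\Gamma\to\Lambda_\rho$ and the number $\delta(\rho)$ depend continuously on $\rho\in\X$ \cite{Sul85,BCLS15}.
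\item[(K3)] Along a $C^1$ path $\rho_t$ in $\X$ there are equivariant diffeomorphisms $\Omega_{\rho_0}\to\Omega_{\rho_t}$ which start at the identity and depend continuously on $t$ and on the path.
\end{enumerate}
To obtain (K3), apply (K2) and the nearest-point projections $\Omega_\rho\to\CH_\rho$. They show that $\Gamma$ acts properly on the open set $\{(\rho,\xi):\xi\in\Omega_\rho\}$, with quotient proper over $\X$. Parallel transport for an invariant Ehresmann connection gives the diffeomorphisms.

The link with scalar curvature is the next proposition. It is known, and we assemble it as in \cite[Section~5]{Den25}.

\begin{proposition}\label{SY}
Let $(M^n,g)$, $n\ge3$, be a closed, connected LCF manifold with developing map $\dev:\widetilde M\to S^n$ and holonomy $\rho$.
\begin{enumerate}
\item[(1)] If $\Sc_g\ge0$ and $g$ is not flat, then $\rho$ is convex cocompact, $\dev$ is a diffeomorphism onto $\Omega_\rho$, and $\delta(\rho)\le(n-2)/2$. The inequality is strict if $\Sc_g>0$.
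\item[(2)] If $\dev$ is injective and $\delta(\rho)<(n-2)/2$, then $[g]$ contains a PSC metric.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By the work of Schoen and Yau \cite[Section~4]{SY88}, completed in \cite{LUY24,CL24}, the map $\dev$ is injective, $\rho$ is discrete and faithful, the image of $\dev$ is $\Omega_\rho$, and $\dim_{\mathcal H}\Lambda_\rho\le(n-2)/2$. If $\Lambda_\rho$ were a point, $g$ would be conformal to a flat metric, and $\Sc_g\ge0$ would force the conformal factor to be constant. If $\Lambda_\rho$ is empty or has two points, the conclusions are clear.

Otherwise $\rho$ is non-elementary. Chang, Qing and Yang \cite[Theorem~0.1]{CQY04} show that such a group is geometrically finite if it is finitely generated, acts cocompactly on $\Omega_\rho$, and has $\dim_{\mathcal H}\Lambda_\rho<n$. Cusps of rank less than $n$ are excluded by the compactness of $M$. A cusp of rank $n$ would give $\dim_{\mathcal H}\Lambda_\rho=\delta(\rho)\ge n/2$. Hence $\rho$ is convex cocompact. For such groups, Nayatani \cite[Corollary~3.4]{Nay97} shows that the Yamabe constant has the sign of $(n-2)/2-\delta(\rho)$.

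(2) The series $u=\sum_\gamma|\rho(\gamma)'|^{(n-2)/2}$ converges smoothly on compact subsets of the image of $\dev$. The conformal Laplacian of the round metric $g_{st}$ sends its terms to the positive functions $n(n-1)|\rho(\gamma)'|^{(n+2)/2}$. Thus $u^{4/(n-2)}g_{st}$ is an invariant PSC metric.
\end{proof}

We shall need developing maps that vary continuously. Let $g$ be an LCF metric in dimension $n\ge3$, and let $e$ be an orthonormal frame at a point $p$. By Liouville's theorem there is a unique germ of a conformal map $\phi:(\R^n,0)\to(M,p)$ with
\begin{equation}\label{chart}
d\phi_0=e,\qquad \phi^*g=(1+O(|x|^2))\,g_{\R^n}.
\end{equation}
This germ depends continuously on $(g,e)$, and so does the developing map which extends its inverse. Indeed, both are obtained by integrating the flat conformal Cartan connection of $g$ along paths.

\section{Deformations of Kleinian groups with small limit sets}\label{3}

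Until the proof of Theorem~\ref{B}, the group $\Gamma$ is infinite, finitely generated and virtually free.

Let $v\in T^1\HH$ be a unit vector with base point $x_v$. Let $\tau_v:\HH\cup S^n\to[-\infty,\infty]$ be the orthogonal projection to the geodesic $s\mapsto\exp(sv)$, read in the parameter $s$. Let $P_v\subset\HH$ be the hyperplane $\{\tau_v=0\}$, and let $X_v\in\mathfrak g$ generate the unit speed translation along the geodesic. The flow of $X_v$ identifies $\HH$ with $P_v\times\R$, and
\begin{equation}\label{fermi}
g_{\HH}=g_{P_v}+\cosh^2\!r\;d\tau_v^2,\qquad X_v=\partial/\partial\tau_v,
\end{equation}
where $r$ is the distance to the geodesic. At infinity, $\tau_v$ is the height function on the cylinder $S^{n-1}\times\R$, and $\tanh\tau_v(\xi)$ is the cosine of the angle between $v$ and $\xi$ at $x_v$.

For $\rho\in\X$ put
\[
m_\rho(v)=\min_{\Lambda_\rho}|\tanh\tau_v|\quad\text{if $\tau_v$ takes both signs on $\Lambda_\rho$,}
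\]
and $m_\rho(v)=0$ otherwise. Thus $m_\rho(v)>0$ exactly when the round sphere bounding $P_v$ misses the limit set and separates it. The function $m_\rho$ is continuous and even. It is a Lipschitz function of $\Lambda_\rho$ in the Hausdorff metric, locally uniformly in $v$. Fix $\eps\in(0,1)$.

\begin{lemma}\label{local}
There is $D=D(\eps)$ with the following property. If $m_\rho(v)\ge\eps$, $p\in P_v$, and $\bar p$ is the point of $\CH_\rho$ nearest to $p$, then $d(x_v,\bar p)\le D$.
\end{lemma}

\begin{proof}
Define $D_0$ by $\tanh D_0=\sqrt{1-\eps^2}$, and use the Klein model centered at $x_v$. The limit set, and hence $\CH_\rho$, lies in the Euclidean cylinder of radius $\tanh D_0$ about the diameter tangent to $v$. Since there are limit points on both sides of $P_v$, there is a point $y\in\CH_\rho\cap P_v$, and $d(y,x_v)\le D_0$. Take a ray in $P_v$ from $x_v$ through $p$. The hyperplane orthogonal to it at distance $D_0$ from $x_v$ supports the cylinder. Hence
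\[
d(p,\bar p)\ge d(p,x_v)-D_0\ge d(p,y)-2D_0 .
\]
The triangle $p\,\bar p\,y$ has angle at least $\pi/2$ at $\bar p$, so
\[
\cosh d(\bar p,y)\le\frac{\cosh d(p,y)}{\cosh d(p,\bar p)}\le e^{2D_0}.
\]
We may take $D=3D_0+1$.
\end{proof}

Let $dv$ be the Liouville measure, normalized so that each unit tangent sphere has mass one. For $p,q\in\HH$ define
\begin{equation}\label{E}
E_\rho(p,q)=\int_{\{v:\ \tau_v(p)<0<\tau_v(q)\}}\big(m_\rho(v)-\eps\big)_+\,X_v\,dv\ \in\mathfrak g .
\end{equation}
By Lemma~\ref{local}, only a compact set of vectors contributes, locally uniformly in $(\rho,p,q)$. Recall that the inner product $\langle X,\dot\sigma\rangle$ of a Killing field with the velocity of a geodesic is constant along the geodesic.

\begin{lemma}\label{cocycle}
The map $E$ has the following properties.
\begin{enumerate}
\item[(1)] $E_\rho(p,q)+E_\rho(q,q')=E_\rho(p,q')$ and $E_\rho(\rho(\gamma)p,\rho(\gamma)q)=\Ad_{\rho(\gamma)}E_\rho(p,q)$.
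\item[(2)] If $\sigma$ is the unit speed geodesic from $p$ to $q$, then $0\le\langle E_\rho(p,q),\dot\sigma\rangle\le C\,d(p,q)$, where $C=C(\eps,n)$.
\item[(3)] $E$ is locally Lipschitz in $(\rho,p,q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Equivariance is clear. Since $\tau_{-v}=-\tau_v$ and $X_{-v}=-X_v$, we have
\[
E_\rho(p,q)=\frac14\int_{T^1\HH}\big(\operatorname{sgn}\tau_v(q)-\operatorname{sgn}\tau_v(p)\big)\big(m_\rho(v)-\eps\big)_+X_v\,dv,
\]
which gives additivity.

(2) If $\tau_v(p)<0<\tau_v(q)$, then $\sigma$ crosses $P_v$ at one point $\sigma(s)$, toward the side to which $X_v$ points. By \eqref{fermi},
\[
0<\langle X_v,\dot\sigma\rangle\le\cosh d(x_v,\sigma(s)).
\]
For a fixed base point $x$, the measure of the unit vectors whose hyperplanes cross an arc of $\sigma$ is at most the angle which the arc subtends at $x$. This angle is at most the integral of $1/\sinh d(x,\sigma(s))$ over the arc. With Lemma~\ref{local} we get
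\[
\langle E_\rho(p,q),\dot\sigma\rangle\le\int_0^{d(p,q)}\!\!\int_{B(\overline{\sigma(s)},D)}\coth d(x,\sigma(s))\,dx\,ds .
\]
The inner integral is bounded in terms of $D$ and $n$, because $1/|x|$ is locally integrable in $\R^{n+1}$.

(3) The same estimate of the measure shows that $\|E_\rho(q,q')\|$ is locally bounded by a multiple of $d(q,q')$. By (1), $E$ is locally Lipschitz in $p$ and $q$. It remains to see that $\Lambda_\rho$ is a locally Lipschitz function of $\rho$.

Fix $\rho_0$. Its limit points are conical, so by compactness and (K2) there are a finite set $S\subset\Gamma$ and $r>0$ with the following property. For $\rho_1,\rho_2$ near $\rho_0$ and $\xi\in\Lambda_{\rho_1}$, some $\gamma\in S$ satisfies $|\rho_2(\gamma)'|\ge2$ on the spherical ball $B(\xi,r)$. We may assume that the Hausdorff distance $h$ of $\Lambda_{\rho_1}$ and $\Lambda_{\rho_2}$ is at most $r$. By symmetry, we may also assume that $h=\operatorname{dist}(\xi,\Lambda_{\rho_2})$ for some $\xi\in\Lambda_{\rho_1}$. The set $\rho_2(\gamma)B(\xi,h)$ misses $\Lambda_{\rho_2}$ and contains $B(\rho_2(\gamma)\xi,2h)$. On the other hand, $\rho_1(\gamma)\xi$ is within $h$ of $\Lambda_{\rho_2}$. Therefore $h\le\operatorname{dist}(\rho_1(\gamma)\xi,\rho_2(\gamma)\xi)$, as required.
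\end{proof}

By Lemma~\ref{cocycle} and (K1), the formula
\[
V_\rho(\gamma)=E_\rho(o,\rho(\gamma)o)
\]
defines a locally Lipschitz vector field on $\X$. We call its flow the \emph{$\eps$-flow}. It is effective when enough spheres miss the limit set. We say that $\rho$ is \emph{$\eps$-separated} if, for every geodesic $\sigma$ with endpoints in $\Lambda_\rho$ and every $x\in\sigma$, there is $v\in T^1\HH$ such that
\begin{equation}\label{sep}
d(x,x_v)<1/\eps,\qquad m_\rho(v)>2\eps,\qquad \tau_v(\sigma(-\infty))<0<\tau_v(\sigma(+\infty)).
\end{equation}

\begin{proposition}\label{flow}
Every trajectory $\rho_t$ of the $\eps$-flow exists in $\X$ for all $t\ge0$, and each length $\ell_{\rho_t}(\gamma)$ is nondecreasing. There is $\kappa=\kappa(\eps,n)>0$ such that
\[
\frac{d}{dt}\ell_{\rho_t}(\gamma)\ge\kappa\,\ell_{\rho_t}(\gamma)\qquad(\gamma\in\Gamma)
\]
at every time at which $\rho_t$ is $\eps$-separated.
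\end{proposition}

\begin{proof}
The first variation formula and Lemma~\ref{cocycle}(2) give
\[
d(o,\rho_0(\gamma)o)\le d(o,\rho_t(\gamma)o)\le e^{Ct}\,d(o,\rho_0(\gamma)o).
\]
On a bounded time interval the trajectory is therefore relatively compact in $\Hom(\Gamma,G)$, and the orbit map of each accumulation point is a quasi-isometric embedding. Such a point has finite kernel. The kernel is trivial, since nontrivial elements of $G$ of a given finite order do not accumulate at the identity. Thus the trajectory stays in a compact subset of $\X$ for bounded times, and it exists for all $t\ge0$.

Let $\gamma$ have infinite order, write $\rho=\rho_t$, and let $p$ lie on the oriented axis $\sigma$ of $\rho(\gamma)$. The smooth function $g\mapsto d(p,gp)-\ell(g)$ has a minimum at $g=\rho(\gamma)$. Hence the derivative of $\ell_{\rho_t}(\gamma)$ is $\langle V_\rho(\gamma),\dot\sigma\rangle$. We have
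\[
V_\rho(\gamma)=E_\rho(o,p)+E_\rho(p,\rho(\gamma)p)-\Ad_{\rho(\gamma)}E_\rho(o,p),
\]
and $\rho(\gamma)$ preserves $\sigma$. It follows that
\begin{equation}\label{dl}
\frac{d}{dt}\ell_{\rho_t}(\gamma)=\langle E_\rho(p,\rho(\gamma)p),\dot\sigma\rangle\ge0 .
\end{equation}

Suppose that $\rho$ is $\eps$-separated. Let $x\in\sigma$ and choose $v$ as in \eqref{sep}. For all $v'$ in a neighborhood of $v$, whose measure depends only on $\eps$ and $n$, we have $d(x_{v'},x_v)<1$ and $|\tanh\tau_{v'}-\tanh\tau_v|<\eps/2$ on $S^n$. Then $m_\rho(v')-\eps>\eps/2$, and $\sigma$ runs from the cap $\{\tanh\tau_{v'}\le-\eps\}$ to the cap $\{\tanh\tau_{v'}\ge\eps\}$. The geodesics joining these caps form a compact family, so $\langle X_{v'},\dot\sigma\rangle$ has a positive lower bound depending only on $\eps$. By Lemma~\ref{local}, $\sigma$ crosses $P_{v'}$ at distance less than $R=D+1+1/\eps$ from $x$.

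Consequently $\langle E_\rho(\sigma(s),\sigma(s+2R)),\dot\sigma\rangle\ge\kappa_0$ for all $s$, where $\kappa_0=\kappa_0(\eps,n)>0$. Additivity and \eqref{dl}, applied to $\gamma^j$, give
\[
j\,\frac{d}{dt}\ell_{\rho_t}(\gamma)\ge\kappa_0\Big\lfloor\frac{j\,\ell_{\rho_t}(\gamma)}{2R}\Big\rfloor .
\]
Let $j\to\infty$ and put $\kappa=\kappa_0/(2R)$.
\end{proof}

As the lengths grow, a trajectory leaves every compact set, and we need one $\eps$ that works along all of it. Fix a free subgroup $F\le\Gamma$ of finite index, and a basis of $F$ with $r$ elements. Let $|\gamma|$ be the word length and $\|\gamma\|$ the cyclically reduced length. For $\lambda>0$ set
\[
\X^\lambda=\{\rho\in\X:\ \ell_\rho(\gamma)\ge\lambda\|\gamma\|\ \text{ for all }\gamma\in F\}.
\]
This set is preserved by conjugation and by every $\eps$-flow. By (K2), each compact subset of $\X$ lies in some $\X^\lambda$.

For each $\gamma\in F$ there is an element $b$, trivial or in the basis, such that the word $b\gamma$ is reduced and cyclically reduced. Hence
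\begin{equation}\label{U}
d(x,\rho(\gamma)x)\ge\lambda|\gamma|-\max_b d(x,\rho(b)x)\qquad(\rho\in\X^\lambda,\ x\in\HH).
\end{equation}
For fixed $\rho\in\X$, the axis of $\rho(b\gamma)$ passes within bounded distance of $o$, so $\ell_\rho(b\gamma)-d(o,\rho(\gamma)o)$ is bounded. It follows that for $\rho,\rho'\in\X$ and $\mu>0$,
\begin{equation}\label{delta}
\ell_{\rho'}\ge\mu\,\ell_\rho\quad\Longrightarrow\quad\delta(\rho')\le\delta(\rho)/\mu .
\end{equation}

A \emph{carrier} for $\rho$ is a simplicial tree $T$ with a free cocompact action of $F$, together with an equivariant map $f:T\to\HH$ which is a geodesic, possibly constant, on each edge. Its length is the sum of the lengths of the $f(e)$ over the edges $e$ of $T/F$. A carrier is \emph{efficient} if its length is within $1$ of the infimum and $T/F$ has at most $3r$ edges. Efficient carriers exist, because removing vertices of valence one and straightening at vertices of valence two do not increase length. We give each edge $e$ of $T$ the length $\max\{1,\operatorname{length}f(e)\}$.

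Consider efficient carriers $f_i:T_i\to\HH$ for a sequence $\rho_i$. After passing to a subsequence, the graphs $T_i/F$ are isomorphic. We identify all $T_i$ with one simplicial tree $T$, with covering group $F'$, and obtain isomorphisms $\alpha_i:F'\to F$. After passing to a further subsequence, the length of each edge either stays bounded or tends to infinity. We call the edge \emph{short} or \emph{long} accordingly. A \emph{block} is a component of the union of the vertices and the short edges. There are finitely many orbits of blocks, and the stabilizer of a block acts cocompactly on it.

\begin{lemma}\label{tree}
For every $\lambda>0$ there is $L$ such that every efficient carrier of every $\rho\in\X^\lambda$ is an $(L,L)$-quasi-isometric embedding.
\end{lemma}

\begin{proof}
It suffices to find uniform constants along a subsequence of any given sequence, so we adopt the notation above. All constants in the proof are independent of $i$, and we write $f=f_i$. Let $Z$ be a block and $H\le F'$ its stabilizer.

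\emph{Step 1: $f|_Z$ is a uniform quasi-isometric embedding.} If $H$ is trivial, $Z$ has bounded diameter. Otherwise fix a basis of $H$ and a vertex $z_0\in Z$. The basis elements $b$ move $f(z_0)$ a bounded distance. Since $\rho_i\in\X^\lambda$, the numbers $\|\alpha_i(b)\|$ and $\|\alpha_i(bb')\|$ are bounded.

If the axes of $g,h\in F$ in the Cayley tree are disjoint, their distance is $(\|gh\|-\|g\|-\|h\|)/2$. By the Helly property of subtrees, some vertex is therefore within bounded distance of the axes of all the $\alpha_i(b)$. So, up to conjugation in $F$, there are only finitely many homomorphisms $\alpha_i|_H$. Finitely generated subgroups of $F$ are undistorted. Hence there is $\lambda'>0$ such that $\ell_{\rho_i}(\alpha_i(h))$ is at least $\lambda'$ times the cyclically reduced length of $h$ in $H$. Inequality \eqref{U}, applied to $H$ at $x=f(z_0)$, finishes this step.

\emph{Step 2: the same holds on the union $Z^+$ of $Z$ and the adjacent long edges.} For $p\in Z^+$, let $z(p)$ be the nearest point of $Z$ and put $s(p)=d(p,z(p))$. By Step~1 it suffices to prove
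\begin{equation}\label{noback}
d(f(p),f(p'))\ge s(p)+d\big(f(z(p)),f(z(p'))\big)+s(p')-C
\end{equation}
for all $p,p'\in Z^+$ which do not lie on a common long edge.

Let $p$ lie on a long edge, and let $q\in T$ be such that the path $[z(p),q]$ meets no translate of the open segment $(z(p),p)$. Subdivide $T$ at the orbits of $p$ and $q$, and slide the end $z(p)$ of the edge $[z(p),p]$ to $q$, equivariantly. This produces another carrier, so efficiency gives
\begin{equation}\label{slide}
d(f(p),f(q))\ge s(p)-1 .
\end{equation}

In particular, \eqref{slide} holds for all $q\in Z$. By Step~1, the closed convex hull $Q$ of $f(Z)$ lies within bounded distance of $f(Z)$. Hence $d(f(p),Q)\ge s(p)-C$, and the projection of $f(p)$ to $Q$ is within bounded distance of $f(z(p))$. The usual estimates for projections to convex sets now give \eqref{noback} if one of the two points lies in $Z$. They also give it if $d(f(z(p)),f(z(p')))$ exceeds a suitable constant $C_1$.

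It remains to treat points on distinct long edges $e,e'$ whose initial points are mapped within $C_1$ of each other. Suppose that the defect in \eqref{noback} tends to infinity along a subsequence; the edges may depend on $i$. Then $f(e)$ and $f(e')$ travel together for longer and longer times. More precisely, there is $C_2$ with the following property. For each fixed $s$ and all large $i$, the points $p_s\in e$ and $p'_s\in e'$ at distance $s$ from $Z$ satisfy $d(f(p_s),f(p_s'))\le C_2$.

If $e'$ is not an $H$-translate of $e$, then \eqref{slide} applies to $p=p_s$ and $q=p_s'$ as soon as the long edges are longer than $2s$. This is impossible for $s>C_2+1$. If $e'=he$ with $1\ne h\in H$, put $g=\rho_i(\alpha_i(h))$ and $y=f(p_s)$. The axis of $g$ lies in $Q$, and $\ell(g)\ge\lambda$. Thus
\[
\sinh\frac{C_2}{2}\ge\sinh\frac{d(y,gy)}2\ge\cosh d(y,Q)\,\sinh\frac\lambda2 ,
\]
which is again impossible for large $s$. This proves \eqref{noback}.

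\emph{Step 3.} A segment of $T$ which is shorter than every long edge lies in some $Z^+$. So $f$ maps geodesics to local quasi-geodesics with uniform constants, on a scale which tends to infinity with $i$. By the local-to-global principle \cite[Chapter~3]{CDP90}, these are uniform quasi-geodesics for large $i$.
\end{proof}

\begin{lemma}\label{long}
If $\lambda$ is large enough and $\rho\in\X^\lambda$, then for any distinct $\xi,\xi'\in\Lambda_\rho$ there is $v\in T^1\HH$ with $|\tau_v|\ge5$ on $\Lambda_\rho$ and $\tau_v(\xi)<0<\tau_v(\xi')$.
\end{lemma}

\begin{proof}
Let $\lambda\ge1$, so that $\X^\lambda\subset\X^1$, and let $f:T\to\HH$ be an efficient carrier. Its quasi-isometry constants do not depend on $\lambda$. The line in $T$ from $\xi$ to $\xi'$ projects to a reduced path in $T/F$, which runs through an embedded circuit. The image of this circuit has length at least $\lambda$. Hence the line contains an edge $e$ such that $f(e)$ has length $l\ge\lambda/(3r)$.

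Let $v$ be the tangent vector to $f(e)$ at its midpoint, directed toward $\xi'$. Every ray in $T$ from the midpoint of $e$ passes through an endpoint of $e$. By the Morse lemma, the geodesic ray from $x_v$ to the corresponding limit point passes within a uniform distance $C$ of the image of that endpoint. The function $\tau_v$ is $1$-Lipschitz, and it is monotone along rays from $x_v$. Thus $|\tau_v|\ge l/2-C$ on $\Lambda_\rho$, and the sign is determined by the side of $e$.
\end{proof}

The Hausdorff dimension enters in the next proposition.

\begin{proposition}\label{separated}
\begin{enumerate}
\item[(1)] For $\lambda>0$ and $\delta_0<1$ there is $\eps>0$ such that every $\rho\in\X^\lambda$ with $\delta(\rho)\le\delta_0$ is $\eps$-separated.
\item[(2)] If $\rho\in\X$ and $\delta(\rho)=1$, there is $\eps>0$ such that every representation near $\rho$ is $\eps$-separated.
\end{enumerate}
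\end{proposition}

\begin{proof}
If either statement fails, there are $\rho_i$, $\sigma_i$ and $x_i\in\sigma_i$ for which no $v$ satisfies \eqref{sep} with $\eps=1/i$; in case (2), also $\rho_i\to\rho$. We may assume that the $x_i$ stay bounded. In case (1) we conjugate, and in case (2) we translate by $\rho_i(\Gamma)$ and use (K2). Pass to a subsequence such that $\sigma_i\to\sigma$ and $\Lambda_{\rho_i}\to\Lambda_\infty$ in the Hausdorff metric.

We claim that almost every orthogonal projection of $\Lambda_\infty\subset\R^{n+1}$ to a line has measure zero. Granting this, some affine hyperplane misses $\Lambda_\infty$ and separates the endpoints of $\sigma$. It meets $S^n$ in the boundary of some $P_v$. Then $m_{\rho_i}(v)$ is bounded away from zero for large $i$, so $v$ or $-v$ satisfies \eqref{sep}, a contradiction. It remains to prove the claim.

(1) We show that $\dim_{\mathcal H}\Lambda_\infty<1$. Take efficient carriers $f_i$, and pass to a subsequence as before. By Lemma~\ref{tree} and the Morse lemma, there are points $y_i\in T$ such that $f_i(y_i)$ stays bounded. The rays from $y_i$ are mapped to uniform quasi-geodesics, whose endpoints make up $\Lambda_{\rho_i}$. If the distance from $y_i$ to the vertices tends to infinity, then $\Lambda_\infty$ has two points.

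Otherwise, after changing the identifications of the $T_i$ with $T$, we may assume that $y_i$ is a fixed vertex of a block $Z$ with stabilizer $H$. Along a subsequence, $\rho_i\circ\alpha_i|_H$ converges to a representation $\rho_\infty$, and the image of each of the countably many long edges adjacent to $Z$ converges to a geodesic ray. The representation $\rho_\infty$ is convex cocompact by Lemma~\ref{tree}, and $\delta(\rho_\infty)\le\delta_0$ by (K2).

Since $T$ is locally finite, a sequence of rays from $y_i$ has a subsequence of one of two kinds. Either all its rays leave $Z$ through the same long edge, or they share longer and longer segments with a fixed ray in $Z$. Hence $\Lambda_\infty$ is contained in the union of $\Lambda_{\rho_\infty}$ and a countable set.

(2) Here $\Lambda_\infty=\Lambda_\rho$ has finite length. By the Besicovitch--Federer theorem \cite[Theorem~18.1]{Mat95}, the claim holds for such a set provided that it meets every $C^1$ curve in a set of length zero. Suppose that it does not, and let $\xi$ be a density point of $\Lambda_\rho$ in such a curve. Use stereographic coordinates with $\xi=0$. As $\xi$ is conical, there are dilations $A_j$, with factors tending to infinity, and elements $\gamma_j\in\Gamma$ such that $\rho(\gamma_j)A_j^{-1}$ converges to some $g\in G$. The sets $A_j\Lambda_\rho$ then converge to $g^{-1}\Lambda_\rho$. By the choice of $\xi$, their limit contains the tangent line of the curve. This is absurd, since $\Gamma$ is virtually free and so $\Lambda_\rho$ is totally disconnected.
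\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
(1) We may assume that $\mathcal K\ne\emptyset$, so that $\Gamma$ is virtually free. There are $\lambda>0$ and $\delta_0<1$ with $\mathcal K\subset\X^\lambda\cap\{\delta\le\delta_0\}$. Choose $\eps$ by Proposition~\ref{separated}(1). By Proposition~\ref{flow} and \eqref{delta}, the $\eps$-flow preserves $\X^\lambda\cap\{\delta\le\delta_0\}$. The trajectories starting in $\mathcal K$ are therefore $\eps$-separated at all times, and the same two results give the stated inequalities. Thus all relative homotopy groups of the pair $(\{\delta<1\},\{\delta<a\})$ vanish. Both spaces are manifolds, so the inclusion is a homotopy equivalence.

(2) The topological dimension of $\Lambda_\rho$ is at most $\dim_{\mathcal H}\Lambda_\rho=1$. Kapovich \cite[Theorem~1.3]{Kap09} shows that the limit set of a non-elementary geometrically finite group is a round sphere if the two dimensions agree. So either $\Lambda_\rho$ is a round circle, or it has dimension zero and $\Gamma$ is virtually free. In the second case, choose $\eps$ by Proposition~\ref{separated}(2). By Proposition~\ref{flow} and \eqref{delta}, the trajectory of the $\eps$-flow through $\rho$ is the required path.
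\end{proof}

\begin{remark}
The exception in Theorem~\ref{B}(2) is necessary. If $\Lambda_\rho$ is a circle, then every convex cocompact representation of $\Gamma$ has a topological circle as limit set, and hence has $\delta\ge1$.
\end{remark}

\section{The space of LCF metrics with PSC on a $3$-manifold}\label{4}

In this section $n=3$, the manifold $M$ is closed, connected and orientable, and $\Gamma=\pi_1(M)$. Let $\CC(M)$ be the space of LCF conformal classes. We topologize it by representing a class $c$ by the metric $g_c\in c$ with a fixed volume density. Let $\CC^+(M)$ consist of the classes that contain a PSC metric. Fix a frame at a point of $\widetilde M$. The Gram--Schmidt process and \eqref{chart} then give a developing map $\dev_c$ and a holonomy $\rho_c$ which depend continuously on $c$.

If $c\in\CC^+(M)$, then $\rho_c\in\X$ and $\delta(\rho_c)<1/2$ by Proposition~\ref{SY}. In particular, $\Gamma$ is virtually free unless $\CC^+(M)$ is empty. We begin with the elementary groups, where the result is a reformulation of \cite[Theorem~1.2]{BK19}; compare \cite[Theorem~D]{Den26}.

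\begin{proposition}\label{elementary}
If $\Gamma$ is finite, then $\CC(M)=\CC^+(M)$ is contractible. If $\Gamma$ is infinite and virtually cyclic, then $\CC^+(M)$ is empty or contractible.
\end{proposition}

\begin{proof}
Bamler and Kleiner prove that the space $\mathrm{Met}_{CC}(M)$ of metrics locally isometric to the round $S^3$ or to the round $S^2\times\R$ is empty or contractible. If $\Gamma$ is finite, it is nonempty by Perelman's elliptization theorem. In this case every $\dev_c$ is a diffeomorphism onto $S^3$. Pull back the visual metric of $S^3$ at the barycenter of the orbit $\rho_c(\Gamma)o$. If $\Gamma$ is infinite and virtually cyclic and $c\in\CC^+(M)$, then $\Lambda_{\rho_c}$ has two points. Pull back the cylindrical metric of radius one on their complement. In both cases we obtain a continuous section of $\mathrm{Met}_{CC}(M)\to\CC^+(M)$, and a retract of a contractible space is contractible.
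\end{proof}

\begin{lemma}\label{reduction}
The space of LCF metrics with PSC on $M$ is homotopy equivalent to $\CC^+(M)$. If $\CC^+(M)$ is weakly contractible, then it is contractible.
\end{lemma}

\begin{proof}
Let $L_c$ be the conformal Laplacian of $g_c$. The metric $u^4g_c$ has PSC if and only if $L_cu>0$. This condition is convex in $u$ and open in $c$. A partition of unity gives a section of the projection to $\CC^+(M)$, and linear interpolation in $u$ retracts the space of metrics onto that section.

For the second statement we may assume that $\Gamma$ is infinite. Let $\mathcal D$ be the space of pairs $(\rho,\Phi)$, where $\rho\in\X$, $\delta(\rho)<1/2$, and $\Phi:\widetilde M\to\Omega_\rho$ is an equivariant diffeomorphism. By (K3), $\mathcal D$ is locally the product of an open subset of $\X$ and an open subset of $\mathrm{Diff}(M)$. It is thus a metrizable Fr\'echet manifold, and so an absolute neighborhood retract \cite{Pal66}. By Proposition~\ref{SY}, the maps $c\mapsto(\rho_c,\dev_c)$ and $(\rho,\Phi)\mapsto\Phi^*[g_{st}]$ exhibit $\CC^+(M)$ as a retract of $\mathcal D$. Hence $\CC^+(M)$ has the homotopy type of a CW complex.
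\end{proof}

Below, weakly contractible spaces are understood to be nonempty. We use isotopy extension with parameters in the form due to Palais \cite{Pal60}: restriction to a compact submanifold is a locally trivial fibration from compactly supported diffeomorphisms to embeddings.

\begin{lemma}\label{balls}
Let $Y$ be a closed, connected, orientable $3$-manifold with finite fundamental group. Let $\phi$ be an embedding into $Y$ of a finite disjoint union of closed Euclidean unit balls. Then the space $\CC(Y,\phi)$ of classes in $\CC(Y)$ for which $\phi$ is conformal is weakly contractible.
\end{lemma}

\begin{proof}
Choose the volume density on $Y$ so that $\phi$ preserves volume. Let $k\ge0$, and let $c_y$, $y\in\partial D^k$, be a continuous family in $\CC(Y,\phi)$. By Proposition~\ref{elementary}, it extends to a family $c_y\in\CC(Y)$, $y\in D^k$. At the center of each ball, apply the Gram--Schmidt process for $g_{c_y}$ to the frame $d\phi_0$, and let $\phi_y$ be the germ given by \eqref{chart}. For $y\in\partial D^k$ we have $\phi_y=\phi$.

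Write $\phi^s(x)=\phi(sx)$ and $\phi_y^s(x)=\phi_y(sx)$ on each ball. The differential of $\phi^{-1}\phi_y$ at each center is upper triangular with positive diagonal, and such matrices form a convex set. Hence, for one small $s>0$ and all $y$, linear interpolation in the chart $\phi$ is an isotopy of embeddings from $\phi^s$ to $\phi^s_y$. It is constant for $y\in\partial D^k$. Isotopy extension gives a continuous family of diffeomorphisms $\Phi_y$ of $Y$ with $\Phi_y\phi^s=\phi_y^s$, and with $\Phi_y=\mathrm{id}$ for $y\in\partial D^k$.

Choose also an isotopy $\Theta_u$, $s\le u\le1$, with $\Theta_1=\mathrm{id}$ and $\Theta_u\phi=\phi^u$. For $y\in\partial D^k$, the classes $\Theta_u^*c_y$ form a homotopy of the given family inside $\CC(Y,\phi)$. Its end extends over $D^k$ by $\Theta_s^*\Phi_y^*c_y\in\CC(Y,\phi)$.
\end{proof}

A \emph{filling system} is a nonempty finite union $\Sigma\subset M$ of disjoint embedded $2$-spheres such that every component of $M\setminus\Sigma$ has finite fundamental group. By van Kampen's theorem, a filling system remains filling when disjoint spheres are added. A \emph{collar} of $\Sigma$ is an embedding $\psi$ of a disjoint union of cylinders $S^2\times[-\eta,\eta]$ which maps the middle spheres onto $\Sigma$. The number $\eta>0$ may depend on the component. Let $\CC(\psi)\subset\CC(M)$ consist of the classes for which $\psi$ is conformal with respect to the metric $g_{S^2}+ds^2$. Put $\CC^+(\psi)=\CC(\psi)\cap\CC^+(M)$.

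\begin{proposition}\label{necks}
For every collar $\psi$ of a filling system $\Sigma$, the space $\CC^+(\psi)$ is weakly contractible.
\end{proposition}

\begin{proof}
Cut $M$ along $\Sigma$. Identify each half collar $S^2\times[0,\eta]$ with a shell in the unit ball by $(\theta,s)\mapsto e^{s-\eta}\theta$, and glue in the rest of the ball. This identifies $\CC(\psi)$ with a finite product of spaces $\CC(Y,\phi)$. By Lemma~\ref{balls}, $\CC(\psi)$ is weakly contractible. We deform it into $\CC^+(\psi)$ by a homotopy which preserves $\CC^+(\psi)$; this proves the proposition.

On each cylinder choose a smooth function $\beta\ge0$ with integral one and support in $(-\eta,\eta)$. For $R\ge0$ put $h_R(s)=\int_0^s(1+R\beta)$. Given $c\in\CC(\psi)$, let $c_R$ agree with $c$ outside the collar and with $[g_{S^2}+dh_R^2]$ on it. Thus $c_R$ is obtained by inserting a cylinder of length $R$ at each sphere. Choose an isotopy $\Phi_R$ of $M$, independent of $c$, with $\Phi_0=\mathrm{id}$ and $\Phi_R\psi(\theta,s)=\psi(\theta,h_R^{-1}(s))$. Then $c\mapsto\Phi_R^*c_R$ is a homotopy of $\CC(\psi)$ in itself. By Proposition~\ref{SY}, it suffices to show that the developing maps are injective and that
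\begin{equation}\label{stretch}
\delta(\rho_{c_R})\le\min\{\delta(\rho_c),\,C/R\},
\end{equation}
where $C$ depends only on $\Sigma$.

The lifts of $\Sigma$ cut $\widetilde M$ into compact simply connected pieces $W$. The dual graph $\mathcal T$ is a tree of bounded valence, on which $\Gamma$ acts cocompactly with finite stabilizers. Each piece, once capped off, is a closed simply connected LCF manifold. So $\dev_c$ maps $W$ diffeomorphically onto the complement of finitely many round balls with disjoint closures. Let $\Pi_W\subset\HH^4$ be the complement of the corresponding open half-spaces. Adjacent regions $\Pi_W$ lie on opposite sides of their common face, and distinct faces of one region are a definite distance apart. Gluing the regions along $\mathcal T$ therefore gives a complete simply connected hyperbolic manifold. In other words, they tile $\HH^4$. In particular, $\dev_c$ is injective. The same holds for $c_R$.

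By Liouville's theorem, each lifted cylinder develops onto an annulus $\{|\tau_v|\le\eta\}$ in $S^3$, with $\tau_v=s$. The tiling for $c_R$ is obtained from the tiling for $c$ by inserting a copy of the slab $\{0\le\tau_v\le R\}$ at each face $P_v$. By \eqref{fermi}, collapsing the slabs along the flow lines of $X_v$ is an equivariant $1$-Lipschitz map, and a path which crosses a slab has length at least $R$. Hence, for an interior point $p$ of $\Pi_W$, regarded as a point of both tilings,
\[
d(p,\rho_{c_R}(\gamma)p)\ge\max\{d(p,\rho_c(\gamma)p),\ R\,d_{\mathcal T}(W,\gamma W)\}.
\]
Balls in $\mathcal T$ grow at most exponentially, and \eqref{stretch} follows.
\end{proof}

No single system of necks need work for a whole family. Let $K$ be a finite simplicial complex. For a vertex $a$, let $K_a\subset K$ be the closed set on which the barycentric coordinate of $a$ is the largest one, ties being allowed. We call a continuous map $K\to\CC^+(M)$ \emph{adapted} if there are collars $\psi_a$ of filling systems $\Sigma_a$, one for each vertex, such that adjacent vertices have disjoint collars and each $K_a$ is mapped into $\CC^+(\psi_a)$. This property persists when the collars are made thinner.

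\begin{proposition}\label{null}
Every adapted map $K\to\CC^+(M)$ is null-homotopic.
\end{proposition}

\begin{proof}
We first embed $K$ in a finite complex $K'$ in which it is null-homotopic, and assign filling systems to the new vertices, so that adjacent vertices still have disjoint systems. Choose a filling system $\Sigma_*$ transverse to all $\Sigma_a$. If it meets none of them, cone off $K$ and assign $\Sigma_*$ to the cone point.

Otherwise, consider all discs in $\Sigma_*$ bounded by a circle of some $\Sigma_a\cap\Sigma_*$. Let $\Delta$ be minimal among them under inclusion, and let $\partial\Delta$ lie on the sphere $S\subset\Sigma_a$. The interior of $\Delta$ misses $\Sigma_a$. If $b$ is adjacent to $a$, then $\Sigma_b$ misses $\partial\Delta$, so by minimality it misses $\Delta$. A thin regular neighborhood of $S\cup\Delta$ has one boundary sphere parallel to $S$ and two others, $S'$ and $S''$. Let $\Sigma_{a'}$ consist of $S'$, $S''$ and close parallel copies of the other spheres of $\Sigma_a$. It is disjoint from $\Sigma_a$ and from the systems of the neighbors of $a$. It meets $\Sigma_*$ transversely, in one circle fewer than $\Sigma_a$ does.

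The system $\Sigma_{a'}$ is filling. Indeed, $\Sigma_a\cup S'\cup S''$ is filling, and deleting $S$ only attaches a three-holed $3$-sphere to another piece along one sphere. Add a vertex $a'$ joined to the closed star of $a$. In the enlarged complex, $K$ is homotopic to the copy of $K$ in which $a'$ replaces $a$. Repeat the procedure with this copy. The total number of circles decreases, so after finitely many steps we can cone off. This gives $K'$.

Choose collars for the new vertices, and make all collars so thin that adjacent ones are disjoint. For a simplex $\sigma$ of $K'$, the union $\psi_\sigma$ of the collars of its vertices is a collar of a filling system, and
\[
\CC^+(\psi_\sigma)=\bigcap_{a\in\sigma}\CC^+(\psi_a).
\]
We extend the given map over the barycentric subdivision of $K'$ by induction on the skeleta. We require the simplex given by a chain $\sigma_0\subset\dots\subset\sigma_j$ to be mapped into $\CC^+(\psi_{\sigma_0})$. On $K$ this holds already, since such a simplex lies in $K_a$ for every $a\in\sigma_0$. If the requirement holds on the proper faces of a simplex, then its boundary is mapped into $\CC^+(\psi_{\sigma_0})$, and Proposition~\ref{necks} gives the extension. The given map thus factors through the null-homotopic inclusion $K\to K'$.
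\end{proof}

It remains to produce adapted families. From now on, $\Gamma$ is virtually free and not virtually cyclic, so that $\partial\Gamma$ is a Cantor set. A \emph{cut} is a nonempty proper subset $A\subset\partial\Gamma$ which is open and closed. Given $c\in\CC^+(M)$, we identify $\partial\Gamma$ with $\Lambda=\Lambda_{\rho_c}$, and $\widetilde M$ with $\Omega_{\rho_c}$. We call $A$ \emph{wide} for $c$ if the convex hulls of $A$ and $\Lambda\setminus A$ are at distance greater than $8$.

The two hulls have disjoint ideal boundaries, so in this case they are joined by a unique shortest segment. Let $v_A$ be its tangent vector at the midpoint, directed toward $A$, and write $\tau_A=\tau_{v_A}$. Then $\tau_A>4$ on $A$ and $\tau_A<-4$ on $\Lambda\setminus A$. By (K2), a given cut is wide on an open subset of $\CC^+(M)$, and $v_A$ depends continuously on $c$ there. Put
\[
N_A=\{\xi\in S^3:0<\tau_A(\xi)<1\}\subset\widetilde M .
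\]

\begin{lemma}\label{wide}
Let $c\in\CC^+(M)$.
\begin{enumerate}
\item[(1)] The annuli $N_A$ of distinct wide cuts are disjoint.
\item[(2)] The group $\Gamma$ acts freely on the wide cuts, with finitely many orbits.
\item[(3)] Let $\mathcal A$ be an invariant set of wide cuts which separates the points of $\partial\Gamma$, and let $0<s<1$. Then the spheres $\{\tau_A=s\}\subset S^3$, $A\in\mathcal A$, project to a filling system in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose coordinates in which a given point of $N_A$ is $\infty$, so that $\Lambda\subset\R^3$. Let $p,q\in\R^3$ be the negative and positive endpoints of the geodesic of $v_A$, and put $l=|p-q|$. Then
\[
e^{\tau_A(\xi)}=e^{\tau_A(\infty)}\,\frac{|\xi-p|}{|\xi-q|}.
\]
Since $e^3-1>19$, the sets $\Lambda\setminus A$ and $A$ lie within $l/19$ of $p$ and of $q$, respectively. Thus $17l/19\le\operatorname{diam}\Lambda\le21l/19$, and two limit points lie in the same one of these sets if and only if their distance is less than $\frac12\operatorname{diam}\Lambda$. So the given point determines the pair $\{A,\Lambda\setminus A\}$. Finally, $N_A$ and $N_{\Lambda\setminus A}$ are disjoint, because $\tau_{\Lambda\setminus A}=-\tau_A$.

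(2) An element which fixes $A$ fixes $v_A$. As $M$ is orientable, it acts by a rotation on the sphere $\{\tau_A=0\}\subset\widetilde M$. It thus has a fixed point in $\widetilde M$, and is trivial. The base points of the $v_A$ lie in $\CH_{\rho_c}$, on which $\Gamma$ acts cocompactly, and by (1) the vectors $v_A$ do not accumulate. Hence there are finitely many orbits.

(3) By (1) and (2), the spheres project to finitely many disjoint embedded spheres. A component $W$ of their complement in $\widetilde M$ is simply connected, by van Kampen's theorem. If an element of infinite order preserved $W$, both of its fixed points would lie in the closure of $W$ in $S^3$. This is impossible, since one of the spheres separates them. So the stabilizer of $W$ is a torsion subgroup of a virtually free group, and is finite.
\end{proof}

\begin{proposition}\label{adapt}
Let $c_y$, $y\in S^k$, be a continuous family in $\CC^+(M)$. Suppose that for each $y$ the wide cuts of $c_y$ separate the points of $\partial\Gamma$. Then the family is homotopic to an adapted one.
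\end{proposition}

\begin{proof}
By Lemma~\ref{wide}(2), the cuts which are wide at a given parameter remain wide near it. So $S^k$ is covered by the interiors of finitely many closed discs $U$, each with an invariant set $\mathcal A_U$ of cuts which separates points and whose members are wide throughout $U$.

Choose disjoint compact intervals $I_0,\dots,I_k\subset(0,1)$ of positive length. Take one cut $A$ from each orbit in $\mathcal A_U$, parametrize the annulus $\{\tau_A\in I_j\}$ conformally by $S^2\times I_j$, and project it to $M$. By Lemma~\ref{wide}, this gives a collar $\psi^j_{U,y}$ of a filling system which is conformal for $c_y$. It can be chosen to depend continuously on $y\in U$. If $j\ne j'$ and $y\in U\cap U'$, then the images of $\psi^j_{U,y}$ and $\psi^{j'}_{U',y}$ are disjoint, by Lemma~\ref{wide}(1). By compactness, their distance in a fixed metric on $M$ is always at least $4\zeta$, for some $\zeta>0$.

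Let $K$ be the barycentric subdivision of a fine triangulation of $S^k$. For a vertex $a$, let $j(a)$ be the dimension of the simplex of which it is the barycenter. Adjacent vertices have different values of $j$. We may assume that the closed star $\mathrm{St}(a)$ lies in one of the discs, $U(a)$. Put
\[
\psi_{a,y}=\psi^{j(a)}_{U(a),y}\quad(y\in\mathrm{St}(a)),\qquad\psi_a=\psi_{a,a}.
\]
We may also assume that the $C^0$ distance from $\psi_{a,y}$ to $\psi_a$ is less than $\zeta$. Let $O_a$ be the open $\zeta$-neighborhood of the image of $\psi_a$. Then $O_a\cap O_b=\emptyset$ for adjacent vertices $a,b$.

Since $\mathrm{St}(a)$ is contractible, isotopy extension gives a continuous family of diffeomorphisms $\Theta_a(y)$, $y\in\mathrm{St}(a)$, supported in $O_a$, with $\Theta_a(a)=\mathrm{id}$ and $\Theta_a(y)\psi_a=\psi_{a,y}$. Let $y_a$ be the barycentric coordinate of $a$, and put $\chi_a(y)=\min\{1,(k+1)y_a\}$. For $0\le u\le1$ define
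\[
\Phi^u_y=\prod_{a:\ y_a>0}\Theta_a\big(a+u\,\chi_a(y)(y-a)\big).
\]
The factors have disjoint supports, $\Phi^u_y$ is continuous in $(u,y)$, and $\Phi^0_y=\mathrm{id}$. For $y\in K_a$ we have $\chi_a(y)=1$, so $\Phi^1_y\psi_a=\psi_{a,y}$ is conformal for $c_y$. Thus $(\Phi^u_y)^*c_y$ is a homotopy to an adapted family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Proposition~\ref{elementary} and Lemma~\ref{reduction}, we may assume that $\CC^+(M)$ is nonempty and that $\Gamma$ is not virtually cyclic. It then suffices to show that every continuous family $c_y\in\CC^+(M)$, $y\in S^k$, $k\ge0$, is null-homotopic.

The holonomies $\rho_{c_y}$ form a compact subset of $\{\delta<1/2\}$, and they lie in some $\X^\lambda$. Let $\rho_{y,t}$ be the deformation of Theorem~\ref{B}(1). It is given by a locally Lipschitz vector field, so the paths $t\mapsto\rho_{y,t}$ depend continuously on $y$ in the $C^1$ topology. Compose $\dev_{c_y}$ with the diffeomorphisms of (K3), and pull back the round conformal class. We obtain a homotopy $c_{y,t}$ of the family, with injective developing maps and with holonomies $\rho_{y,t}$ up to conjugation. Since $\delta(\rho_{y,t})<1/2$, it stays in $\CC^+(M)$ by Proposition~\ref{SY}(2).

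We have $\rho_{y,t}\in\X^{\lambda e^{\kappa t}}$. If $v$ is as in Lemma~\ref{long}, the cut $\Lambda\cap\{\tau_v>0\}$ is wide, since the two convex hulls are at distance at least $10$. Hence, for large $t$ and all $y$, the wide cuts of $c_{y,t}$ separate the points of $\partial\Gamma$. By Propositions~\ref{adapt} and~\ref{null}, the family is null-homotopic.
\end{proof}

\section{Deformations of scalar-flat LCF $4$-manifolds}\label{5}

In dimension~$4$, the borderline value of the critical exponent for the sign of the scalar curvature is $1$, which is also the borderline value in Theorem~\ref{B}. Both alternatives of Theorem~\ref{B}(2) occur. The first occurs for the compact quotients of $\HH^2\times S^2$. The second occurs for the scalar-flat LCF metrics on $(S^1\times S^3)\#(S^1\times S^3)$ that come from the work of LeBrun and Maskit \cite{LM08}.

\begin{proof}[Proof of Theorem~\ref{C}]
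Suppose that $g$ is not flat. By Proposition~\ref{SY}(1), its holonomy $\rho$ is convex cocompact, $\widetilde M\cong\Omega_\rho$, and $\delta(\rho)\le1$. A scalar-flat metric on a closed manifold is not conformal to a PSC metric, so $\delta(\rho)=1$ by Proposition~\ref{SY}(2).

If $\Lambda_\rho$ is a round circle, then $\pi_2(M)\cong\pi_2(S^4\setminus S^1)\ne0$. Deng \cite[Theorem~C]{Den25} shows that (ii) holds for every closed LCF scalar-flat $4$-manifold with $\pi_2\ne0$.

Otherwise, Theorem~\ref{B}(2) gives a $C^1$ path $\rho_t$ with $\delta(\rho_t)<1$ for $t>0$, and $\pi_1(M)$ is virtually free. By (K3), this path is the holonomy of a continuous path of LCF metrics $h_t$ with injective developing maps and with $h_0=g$. By Proposition~\ref{SY}(2), the first eigenvalue of the conformal Laplacian of $h_t$ is positive for $t>0$. Let $u_t$ be the positive first eigenfunction with mean value one. The eigenvalue is simple, so $u_t$ depends continuously on $t$, and $u_0=1$. The metrics $g_t=u_t^2h_t$ satisfy (iii).
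\end{proof}

\begin{remark}
An LCF metric with PSC on a $4$-manifold has positive isotropic curvature. By \cite{CTZ12}, a manifold as in (iii) is therefore diffeomorphic to a connected sum of copies of $\mathbb{RP}^4$ and of compact isometric quotients of $S^3\times\R$. We do not claim that every such sum carries a scalar-flat LCF metric.
\end{remark}

\addcontentsline{toc}{section}{\refname}
\end{document}
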